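\documentclass[a4paper]{amsart}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{intro_thm}{Theorem}
\newtheorem{intro_cor}[intro_thm]{Corollary}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\bary}{bar}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hl}{\overline{H}{}^{\ell^1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The comparison map and measure equivalence rigidity]{Approximate injectivity of the comparison map and measure equivalence rigidity in rank one}
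\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Furman showed in \cite{Furman} that a countable group which is measure equivalent to a lattice in a simple Lie group of higher rank is itself such a lattice, up to finite groups. We prove the same statement for the isometry group of every rank one symmetric space of dimension at least $3$. In particular we remove the integrability assumption from the rigidity theorem of Bader, Furman and Sauer for $\Isom(\mathbb{H}^n_{\R})$, $n\geq 3$. We also show that the dimension and, up to the index of the coupling, the simplicial volume are measure equivalence invariants of closed negatively curved manifolds of dimension at least $3$. The new ingredient concerns the comparison map from bounded to ordinary cohomology: for a hyperbolic group, in all degrees at least $3$ and with arbitrary Banach coefficients, it is injective up to bounded pointwise limits.
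\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ and $\Lambda$ be countable groups. A \emph{coupling} of $\Gamma$ and $\Lambda$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$, with commuting measure preserving actions of the two groups, such that
$$
\Omega=\bigsqcup_{\gamma\in\Gamma}\gamma Y_\Gamma=\bigsqcup_{\lambda\in\Lambda}\lambda Y_\Lambda
$$
for two subsets $Y_\Gamma,Y_\Lambda$ of finite measure. Following Gromov, the groups are called \emph{measure equivalent} if they admit a coupling. This is an equivalence relation, and the basic example is given by two lattices in the same Lie group. Building on Zimmer's cocycle superrigidity, Furman \cite{Furman} proved a converse in higher rank. If $\Lambda$ is measure equivalent to a lattice in a connected simple Lie group with finite center, Lie algebra $\mathfrak g$ and real rank at least $2$, then $\Lambda$ maps with finite kernel onto a lattice in $\Aut(\mathfrak g)$.

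In rank one the following was known (see \cite{FurmanSurvey} for a survey):
\begin{itemize}
\item The statement fails for $\mathrm{SL}(2,\R)$. For instance, the free product of two infinite amenable groups is measure equivalent to a free group \cite{GabFree}.
\item Some rank one groups are distinguished by the Cowling--Haagerup constant \cite{CowZim} or by $\ell^2$-Betti numbers \cite{GabL2}. Neither invariant distinguishes the groups $\Isom(\mathbb{H}^{2k+1}_\R)$ from each other.
\item Rigidity holds for couplings whose cocycles satisfy an integrability condition. For $\Isom(\mathbb{H}^n_\R)$, $n\geq 3$, and integrable couplings, this is the theorem of Bader, Furman and Sauer \cite{BFS}. For the complex hyperbolic analogue see Savini \cite{SavTaut}. In the quaternionic and octonionic cases one has cocycle superrigidity under a square integrability condition \cite{CorZim,FH}.
\end{itemize}
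As far as we know, no rank one case was known for arbitrary couplings. Our main result covers all of them except $\mathrm{SL}(2,\R)$.

\begin{intro_thm}\label{thm rigidity}
Let $X$ be a rank one symmetric space of noncompact type with $\dim X\geq 3$, and let $\Gamma$ be a lattice in $G=\Isom(X)$. Let $(\Omega,m)$ be a coupling of $\Gamma$ with an arbitrary countable group $\Lambda$. Then there is a homomorphism $\rho:\Lambda\rightarrow G$ whose kernel is finite and whose image is a lattice. Moreover, there is a measurable map $\Phi:\Omega\rightarrow G$ such that
$$
\Phi(\gamma\lambda\omega)=\rho(\lambda)\Phi(\omega)\gamma^{-1}
$$
for all $\gamma\in\Gamma$, $\lambda\in\Lambda$ and almost every $\omega\in\Omega$.
\end{intro_thm}

As in higher rank, the essential case is that of a coupling of a lattice with itself. In the terminology of \cite{BFS}, the next theorem says that $G$ is \emph{taut}.

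\begin{intro_thm}\label{thm taut}
Let $\Gamma<G$ be as in Theorem \ref{thm rigidity} and let $\Lambda$ be a second copy of $\Gamma$. Every coupling $(\Omega,m)$ of $\Gamma$ and $\Lambda$ admits an essentially unique measurable map $\Phi:\Omega\rightarrow G$ such that $\Phi(\gamma\lambda\omega)=\lambda\Phi(\omega)\gamma^{-1}$ almost everywhere.
\end{intro_thm}

This completes the classification of lattices in simple Lie groups up to measure equivalence.

\begin{intro_cor}\label{cor classification}
Let $G_1,G_2$ be connected noncompact simple Lie groups with finite center. A lattice in $G_1$ is measure equivalent to a lattice in $G_2$ if and only if $G_1$ and $G_2$ are locally isomorphic.
\end{intro_cor}

\begin{proof}
We may pass to the adjoint groups, and then sufficiency is clear. For necessity we may assume $\mathfrak g_1\not\cong\mathfrak{sl}(2,\R)$. By Furman's theorem or by Theorem \ref{thm rigidity}, a torsion-free cocompact lattice of $G_2$ is isomorphic to a lattice in $\Aut(\mathfrak g_1)$. Strong rigidity gives $\mathfrak g_1\cong\mathfrak g_2$.
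\end{proof}

\subsection*{Approximate injectivity of the comparison map}
A coupling identifies the bounded cohomologies of the two groups, with suitable coefficients \cite{MonodShalom}. On the other hand, the fundamental class of a cocompact lattice is singled out by ordinary homology. The role of integrability in \cite{BFS} is to transport ordinary homology through the coupling as well. Without it, one is led to the kernel of the \emph{comparison map}
$$
\mathrm{comp}^k:H^k_b(\Gamma;E)\longrightarrow H^k(\Gamma;E).
$$
For the continuous bounded cohomology of a semisimple Lie group with real coefficients, injectivity of the comparison map is part of a problem of Monod \cite[Problem A]{MonodICM}. Bucher and Savini \cite{BucSav} established it in degree $3$ for complex hyperbolic spaces and in degree $4$ for real hyperbolic spaces, and we refer to their paper for earlier results. What we need is a statement for lattices and with nontrivial coefficients. Here injectivity is false: it already fails in degree $3$ for surface groups with real coefficients \cite{Soma}. We show that an approximate form of it holds in every degree at least $3$.

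Let $E$ be a Banach space with a linear isometric $\Gamma$-action. We write $C_k(\Gamma;E)$ for the usual (alternating) chains and $C^{\ell^1}_k(\Gamma;E)$ for their $\ell^1$-completion, see Section \ref{sec fillings}. The \emph{reduced $\ell^1$-homology} $\Hl_k(\Gamma;E)$ is the quotient of the $\ell^1$-cycles by the closure of the boundaries.

\begin{intro_thm}\label{thm comparison}
Let $\Gamma$ be a non-elementary hyperbolic group, let $E$ be a Banach space with a linear isometric $\Gamma$-action, and let $k\geq 3$.
\begin{enumerate}
\item Let $c$ be a bounded alternating cocycle whose class lies in the kernel of $\mathrm{comp}^k$. Then there are bounded equivariant cochains $b_j$ such that $\delta b_j\rightarrow c$ pointwise and $\sup_j\|\delta b_j\|_\infty<\infty$.
\item Every cycle of $C^{\ell^1}_k(\Gamma;E)$ is a norm limit of cycles of $C_k(\Gamma;E)$. In particular the map
$$
H_k(\Gamma;E)\longrightarrow \Hl_k(\Gamma;E)
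$$
has dense image.
\end{enumerate}
\end{intro_thm}

The bound on the degree is sharp, since $\Hl_2(\Gamma;\R)$ is infinite dimensional for surface groups \cite{Mitsumatsu}. The proof follows the outline of Mineyev's straightening \cite{Mineyev}, which combines a homological bicombing with linear isoperimetric inequalities. The new point is that both can be constructed at an arbitrarily large scale $R$ with constants independent of $R$. This yields straightening maps which converge to the identity as $R\rightarrow\infty$.

Theorem \ref{thm comparison} implies that every self-coupling of a cocompact lattice has maximal volume. We then deduce Theorem \ref{thm taut} along the lines of \cite{BFS}. To treat all rank one spaces at once we use the barycenter method of Besson, Courtois and Gallot \cite{BCG95,BCG96}, which was adapted to measurable cocycles by Savini \cite{SavNatural}.

\subsection*{Simplicial volume and crossed products}
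Theorem \ref{thm comparison} also applies in variable curvature. For integrable couplings, the following result is due to Bader, Furman and Sauer \cite{BFS}. We denote the simplicial volume of $M$ by $\|M\|$.

\begin{intro_thm}\label{thm simplicial}
Let $M$ and $N$ be closed oriented aspherical manifolds with hyperbolic fundamental groups $\Gamma$ and $\Lambda$, where $\dim M\geq\dim N\geq 2$ and $\dim M\geq 3$. If $(\Omega,m)$ is a coupling of $\Gamma$ and $\Lambda$, then $\dim M=\dim N$. If moreover $M$ and $N$ are negatively curved, then
$$
\frac{\|M\|}{\|N\|}=\frac{m(Y_\Gamma)}{m(Y_\Lambda)}.
$$
\end{intro_thm}

An isomorphism of von Neumann algebras provides no integrability, so the next application requires arbitrary couplings.

\begin{intro_cor}\label{cor factors}
Let $G$ be as in Theorem \ref{thm rigidity}, let $\Gamma<G^\circ$ be a lattice and let $\Lambda$ be a countable group. Suppose that $L^\infty(Y)\rtimes\Gamma\cong L^\infty(Y')\rtimes\Lambda$ for some free ergodic probability measure preserving actions. Then $\Lambda$ maps with finite kernel onto a lattice in $G$.
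\end{intro_cor}

\begin{proof}
By Popa and Vaes \cite{PopaVaes}, $L^\infty(Y)$ is the only Cartan subalgebra of $L^\infty(Y)\rtimes\Gamma$ up to unitary conjugacy. Hence the two actions are orbit equivalent, so the groups are measure equivalent \cite{FurmanSurvey}, and Theorem \ref{thm rigidity} applies.
\end{proof}

\section{Measure valued geodesics and fillings at large scale}\label{sec fillings}

For a set $S$, let $C_k(S)=\bigwedge^{k+1}\R[S]$ be the space of alternating $k$-chains, with the usual boundary operator. The \emph{simplices} $x_0\wedge\dots\wedge x_k$ with distinct vertices form a basis up to sign, and we use the corresponding $\ell^1$-norm. It satisfies $\|v_0\wedge\dots\wedge v_k\|\leq\prod_i\|v_i\|$ for $v_i\in\R[S]$.

A map $u$ from $S$ to the finitely supported probability measures on a set $S'$ induces a chain map $u:C_*(S)\rightarrow C_*(S')$ of norm at most $1$. Given two such maps $u,v$, we define the \emph{prism operator} $P_{u,v}$ by alternating the expression
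$$
\sum_{i=0}^k(-1)^i\,ux_0\wedge\dots\wedge ux_i\wedge vx_i\wedge\dots\wedge vx_k
$$
in $x_0,\dots,x_k$. Then
\begin{equation}\label{eq prism}
\partial P_{u,v}+P_{u,v}\partial=v-u,\qquad \|P_{u,v}\|\leq k+1\ \text{ on } C_k(S).
\end{equation}

In this section and the next one, $\Gamma$ is a non-elementary hyperbolic group and $C_k=C_k(\Gamma)$. Stabilizers of simplices are finite, so $C_*$ is a projective resolution of $\R$ over $\R[\Gamma]$. We set $C_k(\Gamma;E)=C_k\otimes_\Gamma E$, endowed with the quotient of the $\ell^1$-norm on $C_k\otimes E$, and $C_k^{\ell^1}(\Gamma;E)$ is its completion. Every bounded equivariant operator $C_k\rightarrow C_l$ induces an operator between these completions, with the same bound.

We fix a left invariant metric $d$ on $\Gamma$, quasi-isometric to a word metric, with the following two properties. Here $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$.
\begin{itemize}
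\item It is \emph{strongly hyperbolic}: for all $x,y,z,p\in\Gamma$,
\begin{equation}\label{eq strong}
e^{-(y|z)_x}\leq e^{-(y|p)_x}+e^{-(p|z)_x}.
\end{equation}
\item It is \emph{roughly geodesic}: there is $D\geq0$ such that for all $x,y\in\Gamma$ and $0\leq s\leq d(x,y)$, the function
$$
\varepsilon^s_{xy}(p):=\max\{d(x,p)-s,\ d(p,y)-d(x,y)+s\}
$$
takes a value at most $D$.
\end{itemize}
A suitable multiple of the Green metric of a simple random walk on $\Gamma$ is such a metric, see \cite{NicaSpakula} and \cite{BHM}.

\begin{dfn}
For $x,y\in\Gamma$ and $0<s<d(x,y)$, let $\mu^s_{xy}$ be the probability measure on $\Gamma$ proportional to
$$
w^s_{xy}:=\max\{D+1-\varepsilon^s_{xy},\,0\}.
$$
For $s\leq0$ we set $\mu^s_{xy}=x$, and for $s\geq d(x,y)$ we set $\mu^s_{xy}=y$.
\end{dfn}

These measures are finitely supported, equivariant in $(x,y)$ and piecewise continuous in $s$. They satisfy
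\begin{equation}\label{eq reversal}
\mu^s_{xy}=\mu^{d(x,y)-s}_{yx}.
\end{equation}

\begin{lem}\label{lem geodesics}
There are constants $\kappa,A$ such that the following holds for all $x,y,z\in\Gamma$.
\begin{enumerate}
\item If $0\leq s\leq d(x,y)$ and $p\in\supp\mu^s_{xy}$, then $|d(x,p)-s|\leq\kappa$ and $d(p,y)\leq d(x,y)-s+\kappa$.
\item If in addition $0\leq t\leq d(x,z)$, $p'\in\supp\mu^t_{xz}$ and $\min\{s,t\}\leq(y|z)_x$, then $d(p,p')\leq|s-t|+\kappa$.
\item For every $s\in\R$ we have $\|\mu^s_{xy}-\mu^s_{xz}\|\leq Ae^{s-(y|z)_x}$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\kappa=4D+7$. In (1) we have $\varepsilon^s_{xy}(p)\leq D+1$. Together with the triangle inequality this gives
$$
|d(x,p)-s|\leq D+1,\qquad (p|y)_x\geq s-D-1,
$$
and (1) follows. Applying \eqref{eq strong} twice, we get in (2)
$$
(p|p')_x\geq\min\{(p|y)_x,(y|z)_x,(z|p')_x\}-\log3\geq\min\{s,t\}-D-1-\log 3.
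$$
Hence $d(p,p')=d(x,p)+d(x,p')-2(p|p')_x\leq|s-t|+\kappa$.

For (3) we take $A\geq2$, so that only the range $0<s<(y|z)_x$ needs a proof. Both $w=w^s_{xy}$ and $w'=w^s_{xz}$ vanish at $p$ unless $d(x,p)\leq s+D+1$. For such $p$ the numbers $(p|y)_x$ and $(p|z)_x$ are at most $s+D+1$, so the mean value theorem and \eqref{eq strong} give
$$
|(p|y)_x-(p|z)_x|\leq e^{s+D+1}\,|e^{-(p|y)_x}-e^{-(p|z)_x}|\leq e^{s+D+1-(y|z)_x}.
$$
Since $d(p,y)-d(x,y)=d(x,p)-2(p|y)_x$, we obtain $|w(p)-w'(p)|\leq2e^{s+D+1-(y|z)_x}$. By (2), each of $w,w'$ is supported in a ball of radius $\kappa$, whose cardinality is a constant. Their total masses are at least $1$, so normalizing them increases their distance at most by a factor $2$. This proves (3).
\end{proof}

Let $C_k^r\subset C_k$ be the span of the simplices of diameter at most $r$. The point of the next proposition is that the constant does not depend on $r$.

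\begin{prop}\label{prop filling}
For every $r>0$ there is $r'>0$ with the following property. If $k\geq1$, every cycle $z\in C_k^r$ is the boundary of a chain $b\in C_{k+1}^{r'}$ with
$$
\|b\|\leq(2k+3)\|z\|.
$$
\end{prop}

\begin{proof}
We may enlarge $r$, so we assume $r\geq3\kappa+2$ and $Ae^{-r/2}\leq1/2$. We write $|x|=d(e,x)$.

Suppose first that $k=1$. A real $1$-cycle is a positive combination of closed edge paths, without cancellation. It is therefore enough to fill a closed path $(x_i)_{i\in\Z/l}$, with steps of length at most $r$, by at most $5l$ triangles of diameter at most $3r$. For $l\leq7$, coning from a vertex requires at most $5$ such triangles. For $l>7$, choose $x=x_i$ with $|x|$ maximal and set $u=x_{i-2}$, $v=x_{i+2}$. By \eqref{eq strong},
$$
d(u,v)+|x|\leq\max\{d(u,x)+|v|,\ d(v,x)+|u|\}+2\log2,
$$
so $d(u,v)\leq2r+2$. By Lemma \ref{lem geodesics}(2), we can join $u$ to $v$ by three steps of length at most $(2r+2)/3+\kappa\leq r$. Replacing the four old steps with the three new ones shortens the path, and changes it by a closed path with seven steps. We conclude by induction on $l$.

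Suppose now that $k\geq2$. Define the \emph{level} of $x\in\Gamma$ as $j(x)=\lfloor|x|/r+1/2\rfloor$. Call a simplex \emph{slim} if its diameter is at most $2r$ and the levels of any two of its vertices differ by at most $1$. Simplices of diameter at most $r$ are slim. We push points towards $e$ by setting
$$
Tx:=\mu^{s(x)}_{ex},\qquad s(x):=r\max\{j(x)-2,0\}.
$$
By Lemma \ref{lem geodesics}(1), every point of $\supp Tx$ has level $\max\{j(x)-2,0\}$ and lies at distance at most $3r$ from $x$.

Let $x,y$ be vertices of a slim simplex $\sigma$, with $j(x)\leq j(y)$. Then
\begin{equation}\label{eq level}
(x|y)_e\geq r\,(j(x)-3/2).
\end{equation}
In particular $s(x)\leq(x|y)_e$, and by Lemma \ref{lem geodesics}(2) the points of $\supp Tx$ and $\supp Ty$ are at distance at most $r+\kappa\leq 2r$. Thus $T\sigma$ is a combination of slim simplices. Since $k\geq2$, the simplex $\sigma$ has two distinct vertices $x,y$ of the same level. If this level is at most $2$, then $Tx=Ty=e$. Otherwise \eqref{eq level} and Lemma \ref{lem geodesics}(3) give $\|Tx-Ty\|\leq Ae^{-r/2}$. As $Tx\wedge Ty=Tx\wedge(Ty-Tx)$, in both cases
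$$
\|T\sigma\|\leq1/2.
$$
It follows that $T^iz$ is a combination of slim simplices with $\|T^iz\|\leq2^{-i}\|z\|$. It vanishes for large $i$, because all vertices eventually reach $e$. By \eqref{eq prism}, the finite sum
$$
b:=\sum_{i\geq0}P_{T,\mathrm{id}}\,T^iz\ \in\ C^{8r}_{k+1}
$$
satisfies $\partial b=z$ and $\|b\|\leq2(k+1)\|z\|$.
\end{proof}

\section{Proof of Theorem \ref{thm comparison}}\label{sec comparison}

For $R\geq1$ we join $x$ to $y$ by steps of length $R$ and average over their positions:
$$
q_R(x,y):=\frac1R\int_\R\mu^s_{xy}\wedge\mu^{s+R}_{xy}\,ds.
$$
The integrand vanishes outside $[-R,d(x,y)]$. The chain $q_R(x,y)$ is equivariant in $(x,y)$, it is antisymmetric by \eqref{eq reversal}, and it lies in $C_1^{R+\kappa}$ by Lemma \ref{lem geodesics}(2).

\begin{lem}\label{lem bicombing}
For all $x,y,z\in\Gamma$ and $R\geq1$ we have:
\begin{enumerate}
\item $\partial q_R(x,y)=y-x$;
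\item $\|q_R(x,y)-x\wedge y\|\leq3d(x,y)/R$, provided that $d(x,y)\leq R$;
\item $\|q_R(x,y)+q_R(y,z)+q_R(z,x)\|\leq3+6A$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $l=d(x,y)$. We have
$$
\partial q_R(x,y)=\frac1R\int_{-R}^l(\mu^{s+R}_{xy}-\mu^s_{xy})\,ds=\frac1R\int_l^{l+R}\mu^s_{xy}\,ds-\frac1R\int_{-R}^0\mu^s_{xy}\,ds=y-x.
$$
If $l\leq R$, the integrand defining $q_R(x,y)$ equals $x\wedge y$ on $[l-R,0]$. The rest of $[-R,l]$ has length $2l$, and (2) follows.

For (3), set $a=(y|z)_x$ and $a'=(x|z)_y$, so that $a+a'=l$. Define
$$
L_{xy}:=\frac1R\int_{-\infty}^{a-R}\mu^s_{xy}\wedge\mu^{s+R}_{xy}\,ds,
$$
and similarly for the other five ordered pairs of vertices. By \eqref{eq reversal}, the range $s\geq a$ contributes $-L_{yx}$ to $q_R(x,y)$. The remaining range has length $R$, so
$$
\|q_R(x,y)-L_{xy}+L_{yx}\|\leq1.
$$
By Lemma \ref{lem geodesics}(3),
$$
\|L_{xy}-L_{xz}\|\leq\frac AR\int_{-\infty}^{a-R}(e^{s-a}+e^{s+R-a})\,ds\leq2A.
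$$
Adding these estimates over the three sides and the three vertices gives (3).
\end{proof}

\begin{prop}\label{prop straightening}
For every $R\geq1$ there is an equivariant chain map $\psi^R:C_*\rightarrow C_*$ with the following properties, where the constants $A_k$ do not depend on $R$.
\begin{enumerate}
\item For each $k$ there is $r=r(k,R)$ such that $\psi^R(C_k)\subset C_k^r$.
\item If $\sigma$ is a $k$-simplex with $\diam\sigma\leq R$, then $\|\psi^R\sigma-\sigma\|\leq A_k\diam(\sigma)/R$.
\item If $k\geq2$, then $\|\psi^R\sigma\|\leq A_k$ for every $k$-simplex $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\psi^Rx=x$ and $\psi^R(x\wedge y)=q_R(x,y)$. Let $k\geq2$ and suppose that $\psi^R$ has been defined in lower degrees. For a $k$-simplex $\sigma$, the chain $\psi^R\partial\sigma$ is a cycle. Its norm is bounded independently of $\sigma$ and $R$, by Lemma \ref{lem bicombing}(3) if $k=2$ and by induction if $k>2$.

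We apply Proposition \ref{prop filling} with $r=\max\{R,r(k-1,R)\}$. If $\diam\sigma>R$, let $\psi^R\sigma$ be the resulting filling of $\psi^R\partial\sigma$. If $\diam\sigma\leq R$, let $\psi^R\sigma=\sigma+b$, where $b$ is the resulting filling of the cycle $\psi^R\partial\sigma-\partial\sigma$. This cycle has norm at most $(k+1)A_{k-1}\diam(\sigma)/R$. Properties (1), (2) and (3) follow.

To obtain equivariance, we make this choice for one simplex in each orbit, average it with signs over the finite stabilizer of the vertex set, and extend by translation. This preserves the three properties and the identity $\partial\psi^R\sigma=\psi^R\partial\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm comparison}]
Since $k\geq3$, the map $\psi^R$ is bounded in both degrees $k$ and $k-1$.

(1) We regard alternating cochains as equivariant linear maps $C_*\rightarrow E$. By assumption $c=\delta b$ for a possibly unbounded cochain $b$. There are finitely many orbits of simplices of diameter at most $r$, so $b$ is bounded on each $C^r_{k-1}$. Hence $b_R=b\circ\psi^R$ is a bounded cochain. Its coboundary $c\circ\psi^R$ has norm at most $A_k\|c\|_\infty$, and it converges pointwise to $c$ as $R\rightarrow\infty$.

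(2) The map $\psi^R$ extends to $C_k^{\ell^1}(\Gamma;E)$ and to $C_{k-1}^{\ell^1}(\Gamma;E)$, and the identity $\partial\psi^R=\psi^R\partial$ on $C_k^{\ell^1}(\Gamma;E)$ holds by continuity. The subspace $C_k^r\otimes_\Gamma E$ is a finite direct sum of Banach spaces, so it is closed. Thus, for an $\ell^1$-cycle $z$, the chain $\psi^Rz$ is a cycle of $C_k(\Gamma;E)$. In degree $k$ the operators $\psi^R$ are uniformly bounded, and they converge to the identity on the dense subspace $C_k(\Gamma;E)$. Therefore $\psi^Rz\rightarrow z$.
\end{proof}

\section{The degree of a coupling and proof of Theorem \ref{thm simplicial}}\label{sec degree}

Let $(\Omega,m)$ be a coupling of $\Gamma$ and $\Lambda$. The group $\Gamma$ preserves the finite measure on $\Lambda\backslash\Omega\cong Y_\Lambda$, and $\Lambda$ preserves the one on $\Gamma\backslash\Omega\cong Y_\Gamma$. The coupling is \emph{ergodic} if $\Gamma\times\Lambda$ acts ergodically, and then both these actions are ergodic. Every coupling is an integral of ergodic couplings, with the same sets $Y_\Gamma$ and $Y_\Lambda$ \cite[Section 2]{Furman}.

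We recall the homological form of the induction of Monod and Shalom \cite{MonodShalom}, compare \cite{BFS}. Let $S$ be either $\Gamma$ or $\Lambda$, the other group acting trivially on it, and let $\overline{C}_k(S)$ be the completion of $C_k(S)$. Denote by $\mathcal C_k(S)$ the quotient of $L^1(\Omega;\overline{C}_k(S))$ by the closed span of the elements $gz-z$, with $g\in\Gamma\times\Lambda$. Summation over the orbits of the group acting trivially on $S$ gives isometric identifications
$$
\mathcal C_*(\Gamma)=C_*^{\ell^1}(\Gamma;L^1(\Lambda\backslash\Omega)),\qquad
\mathcal C_*(\Lambda)=C_*^{\ell^1}(\Lambda;L^1(\Gamma\backslash\Omega)).
$$
Define $f_\omega:\Gamma\rightarrow\Lambda$ by the condition $\gamma^{-1}\omega\in f_\omega(\gamma)Y_\Lambda$. Then
$$
f_{\gamma\lambda\omega}(\gamma\gamma')=\lambda f_\omega(\gamma').
$$
Applying $f_\omega$ to the value of a chain at $\omega$ therefore defines a chain map $f_*:\mathcal C_*(\Gamma)\rightarrow\mathcal C_*(\Lambda)$ of norm at most $1$.

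\begin{lem}\label{lem induction}
The map $f_*$ induces isometric isomorphisms
$$
\Hl_k(\Gamma;L^1(\Lambda\backslash\Omega))\cong\Hl_k(\Lambda;L^1(\Gamma\backslash\Omega)).
$$
\end{lem}

\begin{proof}
Exchanging the two groups gives maps $f'_\omega:\Lambda\rightarrow\Gamma$ and a chain map $f'_*$ of norm at most $1$. The prism operators between $\mathrm{id}$ and $f'_\omega f_\omega$ form an equivariant, uniformly bounded family. They induce a bounded homotopy between the identity and $f'_*f_*$. The same holds for $f_*f'_*$.
\end{proof}

Suppose that $\Gamma=\pi_1(M)$ for a closed oriented aspherical $n$-manifold $M$. Choose $z_M\in\Z[\Gamma^{n+1}]$ whose image in the coinvariants is a fundamental cycle. Let $[M]_\Omega\in\Hl_n(\Gamma;L^1(\Lambda\backslash\Omega))$ be the class obtained by tensoring it with the constant function $1$. Integration provides a left inverse of the inclusion of the constants, up to the factor $m(Y_\Lambda)$, and finite chains are dense in $\ell^1$-chains. Hence
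\begin{equation}\label{eq norm}
\|[M]_\Omega\|=m(Y_\Lambda)\,\|M\|.
\end{equation}
Let $c:\Omega\times\Gamma^{n+1}\rightarrow\R$ be bounded, measurable, $(\Gamma\times\Lambda)$-invariant, and a cocycle in the variables from $\Gamma$. Its alternation defines a continuous functional on reduced $\ell^1$-homology, and
\begin{equation}\label{eq pairing}
\langle c,[M]_\Omega\rangle=\int_{Y_\Lambda}c(\omega;z_M)\,dm(\omega).
\end{equation}
This formula also holds when $c$ is not alternating, since $c$ differs from its alternation by the coboundary of a bounded invariant cochain.

\begin{prop}\label{prop degree}
Let $M,N$ be as in the first sentence of Theorem \ref{thm simplicial} and let $\Omega$ be an ergodic coupling of their fundamental groups. Then $\dim M=\dim N$, and there is a real number $\deg\Omega$ such that
$$
f_*[M]_\Omega=\deg\Omega\cdot[N]_\Omega,\qquad|\deg\Omega|\,m(Y_\Gamma)\,\|N\|=m(Y_\Lambda)\,\|M\|>0.
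$$
\end{prop}

\begin{proof}
Let $n=\dim M$ and $E=L^1(\Gamma\backslash\Omega)$. Since $\Gamma$ is hyperbolic, $\|M\|>0$ by \cite{Mineyev}. By Lemma \ref{lem induction} and \eqref{eq norm}, the class $f_*[M]_\Omega\in\Hl_n(\Lambda;E)$ is nonzero. By Theorem \ref{thm comparison}, the image of $H_n(\Lambda;E)$ is dense in this space. In particular $H_n(\Lambda;E)\neq0$, so $\dim N=n$.

Poincar\'e duality and ergodicity now give $H_n(\Lambda;E)\cong E^\Lambda=\R$. A line is closed, so $\Hl_n(\Lambda;E)$ is spanned by $[N]_\Omega$. This defines $\deg\Omega$, and the last equality follows by taking norms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm simplicial}]
The identity $m(Y_\Lambda)\|M\|=m(Y_\Gamma)\|N\|$ is linear in $m$, so we may assume that $\Omega$ is ergodic. By Proposition \ref{prop degree}, both manifolds have the same dimension $n$. It remains to show that $|\deg\Omega|=1$ when they are negatively curved. We will prove that $\deg\Omega$ is an integer. Exchanging the two groups then shows that its inverse is an integer too.

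Fix $o\in\widetilde N$ and a fundamental domain $\mathcal D\subset\widetilde N$. Let $\chi(\lambda_0,\dots,\lambda_n)\in L^1(\widetilde N)$ be the signed multiplicity function of the straight simplex on $\lambda_0o,\dots,\lambda_no$, defined by iterated geodesic coning. It is integer valued, and its norm is uniformly bounded \cite{InoueYano}. The map $\chi$ is an equivariant cocycle, and $\sum_\lambda\chi(\lambda z_N)=1$ almost everywhere.

Let $\Gamma$ act trivially on $\widetilde N$. For a bounded measurable invariant function $u$ on $\Omega\times\widetilde N$, consider the bounded invariant cocycle
$$
c_u(\omega;\lambda_0,\dots,\lambda_n):=\int_{\widetilde N}u(\omega,y)\,\chi(\lambda_0,\dots,\lambda_n)(y)\,dy.
$$
The function $y\mapsto\int_{Y_\Gamma}u(\omega,y)\,dm(\omega)$ is $\Lambda$-invariant, so
$$
\langle c_u,[N]_\Omega\rangle=\int_{Y_\Gamma\times\mathcal D}u.
$$
The function $\theta(\omega,y)=\chi(f_\omega z_M)(y)$ is integer valued, $\Lambda$-invariant and integrable on $Y_\Lambda\times\widetilde N$. It is therefore integrable on $\Omega\times\mathcal D$, which is another fundamental domain for $\Lambda$. Thus $\Theta(\omega,y)=\sum_\gamma\theta(\gamma\omega,y)$ is almost everywhere a finite sum of integers, and by \eqref{eq pairing}
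$$
\langle c_u,f_*[M]_\Omega\rangle=\int_{Y_\Lambda\times\widetilde N}u\,\theta=\int_{\Omega\times\mathcal D}u\,\theta=\int_{Y_\Gamma\times\mathcal D}u\,\Theta.
$$
The restriction of $u$ to $Y_\Gamma\times\mathcal D$ is arbitrary, so $\Theta=\deg\Omega$ almost everywhere.
\end{proof}

\section{The barycenter map and self-couplings}\label{sec barycenter}

Let $X$ be a rank one symmetric space of noncompact type and dimension $n\geq3$, and let $G=\Isom(X)$. Fix an orientation and a point $o\in X$. For $\xi\in\partial X$ let $b_\xi$ be the Busemann function vanishing at $o$. The trace of its Hessian is a constant $h>0$. The visual probability measures satisfy
\begin{equation}\label{eq visual}
d\nu_x(\xi)=e^{-hb_\xi(x)}d\nu_o(\xi),\qquad\int db_\xi(v)^2\,d\nu_x(\xi)=\frac{|v|^2}{n}\quad\text{for } v\in T_xX.
\end{equation}
Let $\mathcal M$ be the set of non-atomic probability measures on $\partial X$. For $\mu\in\mathcal M$, the function $\int b_\xi\,d\mu(\xi)$ is proper and has positive definite Hessian. Its minimum point is the \emph{barycenter} $\bary(\mu)$. The map $\bary$ is $G$-equivariant and $\bary(\nu_x)=x$, see \cite{BCG95}. At the barycenter we consider the symmetric endomorphisms
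$$
H_\mu=\int db_\xi\otimes db_\xi\,d\mu(\xi),\qquad K_\mu=\int\nabla db_\xi\,d\mu(\xi),
$$
whose traces are $1$ and $h$. We use the following inequality of Besson, Courtois and Gallot \cite{BCG95,BCG96}. For the octonionic plane, its proof is due to Ruan \cite{Ruan}.

\begin{thm}\label{thm BCG}
For every $\mu\in\mathcal M$ we have $(\det H_\mu)^{1/2}/\det K_\mu\leq(\sqrt n/h)^n$. Equality implies $H_\mu=\frac1n\mathrm{Id}$.
\end{thm}

We record its standard consequence in the form that we need.

\begin{lem}\label{lem jacobian}
Let $(Z,\pi)$ be a finite measure space and let $\eta:Z\rightarrow\partial X$ be measurable, with $\eta_*\pi$ non-atomic. Let $t\mapsto\theta_t$ be a smooth map from a Riemannian $n$-manifold to the unit sphere of $L^2(Z,\pi)$, with $\|d\theta\|\leq L$. Then $F(t)=\bary(\eta_*(\theta_t^2\pi))$ is smooth and
$$
|\Jac F|\leq(2L\sqrt n/h)^n.
$$
If $L=h/(2\sqrt n)$ and $|\Jac F(t)|=1$, then $dF_t$ is an isometry.
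\end{lem}

\begin{proof}
The point $F(t)$ is characterized by the equation $\int(db_\eta)_{F(t)}\,\theta_t^2\,d\pi=0$, so $F$ is smooth by the implicit function theorem. Differentiating this equation and applying the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq differential}
|\langle K\,dF(v),v'\rangle|=2\Big|\int db_\eta(v')\,\theta_t\,d\theta(v)\,d\pi\Big|\leq2L\,|v|\,\langle Hv',v'\rangle^{1/2}.
\end{equation}
Thus $(K\,dF)(K\,dF)^*\leq4L^2H$. Taking determinants and using Theorem \ref{thm BCG} gives the bound. In the case of equality, $H=\frac1n\mathrm{Id}$ and $\det K=(h/n)^n$. As $K$ is positive with trace $h$, this forces $K=\frac hn\mathrm{Id}$. For $L=h/(2\sqrt n)$, inequality \eqref{eq differential} then gives $\|dF_t\|\leq1$. A linear map of norm at most $1$ with determinant $\pm1$ is an isometry.
\end{proof}

We identify the standard simplex, by radial projection, with $\Delta^n=\{a\in\R^{n+1}_{\geq0}:\sum a_i^2=1\}$. Following Lafont and Schmidt \cite{LafontSchmidt}, for $\mu_0,\dots,\mu_n\in\mathcal M$ we let $V(\mu_0,\dots,\mu_n)$ be the signed volume of the simplex
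$$
\Delta^n\longrightarrow X,\qquad a\longmapsto\bary\Big(\sum_ia_i^2\mu_i\Big).
$$
The function $V$ is Borel, alternating and $G^\circ$-invariant, and it is a cocycle by Stokes' theorem. It is bounded by Lemma \ref{lem jacobian}, applied to the disjoint union of the spaces $(\partial X,\mu_i)$ and to the function $\theta_a$ equal to $a_i$ on the $i$-th of them.

For the rest of this section, $\Gamma<G^\circ$ is a torsion-free cocompact lattice, $M=\Gamma\backslash X$, and $(\Omega,m)$ is a coupling of $\Gamma$ with a second copy $\Lambda$ of $\Gamma$. The action of $\Gamma$ on $(\Lambda\backslash\Omega)\times\partial X$ is amenable \cite[Section 4.3]{Zimmer}. Applying this to the cocycle of the coupling, we obtain a measurable map $\phi:\Omega\times\partial X\rightarrow\Prob(\partial X)$ such that
$$
\phi(\gamma\lambda\omega,\gamma\xi)=\lambda_*\phi(\omega,\xi)
$$
almost everywhere. Let $\mathcal U$ be the set of probability measures having a positive continuous density with respect to $\nu_o$. We view it as a convex subset of $C(\partial X)$. For $\nu\in\mathcal U$ we set $\phi_\omega(\nu)=\int\phi(\omega,\xi)\,d\nu(\xi)$, so that
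\begin{equation}\label{eq equivariance}
\phi_{\gamma\lambda\omega}(\gamma_*\nu)=\lambda_*\phi_\omega(\nu).
\end{equation}

\begin{lem}\label{lem atoms}
For almost every $\omega$ we have $\phi_\omega(\mathcal U)\subset\mathcal M$.
\end{lem}

\begin{proof}
We may assume that $\Omega$ is ergodic. The mass given by $\phi(\omega,\xi)\otimes\phi(\omega,\xi')$ to the diagonal is a $\Gamma$-invariant function on $(\Lambda\backslash\Omega)\times\partial X\times\partial X$. This action is ergodic by Moore's theorem \cite[Section 2.2]{Zimmer}, because the stabilizer in $G^\circ$ of two distinct boundary points is not compact. So the function is almost everywhere equal to a constant $c$.

Let $\alpha_{\omega,x}$ be the atomic part of $\phi_\omega(\nu_x)$, viewed as a vector in $\ell^2(\partial X)$. By Fubini's theorem, for almost every $\omega$ we have $\langle\alpha_{\omega,x},\alpha_{\omega,y}\rangle=c$ for all $x,y\in X$. Hence $\|\alpha_{\omega,x}-\alpha_{\omega,y}\|^2=0$, and $\alpha_\omega=\alpha_{\omega,x}$ does not depend on $x$. By \eqref{eq equivariance} we have $\alpha_{\gamma\lambda\omega}=\lambda_*\alpha_\omega$. Integrating over $\Gamma\backslash\Omega$ gives a finite $\Lambda$-invariant measure on $\partial X$, which must be zero. Thus $\phi_\omega(\nu_o)$ has no atoms. All the measures $\phi_\omega(\nu)$ are equivalent to it.
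\end{proof}

We can now define, for almost every $\omega$, the \emph{natural map}
$$
F_\omega:X\longrightarrow X,\qquad F_\omega(x):=\bary(\phi_\omega(\nu_x)).
$$
It depends measurably on $\omega$, and $F_{\gamma\lambda\omega}=\lambda F_\omega\gamma^{-1}$ by \eqref{eq equivariance}.

\begin{prop}\label{prop isometry}
For almost every $\omega$ the map $F_\omega$ is an isometry.
\end{prop}

\begin{proof}
We may again assume that $\Omega$ is ergodic. Endow $Z=\partial X\times\partial X$ with the measure $\pi_\omega=\int\delta_\xi\otimes\phi(\omega,\xi)\,d\nu_o(\xi)$, and let $\eta$ be the second projection. If $\theta$ is the square root of the density of $\nu\in\mathcal U$, viewed as a function of the first variable, then $\phi_\omega(\nu)=\eta_*(\theta^2\pi_\omega)$. On functions of the first variable, the norm of $L^2(\pi_\omega)$ is the norm of $L^2(\nu_o)$. By \eqref{eq visual}, the map $x\mapsto e^{-hb_\xi(x)/2}$ satisfies the hypothesis of Lemma \ref{lem jacobian} with $L=h/(2\sqrt n)$. Therefore
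\begin{equation}\label{eq jacobian one}
|\Jac F_\omega|\leq1.
\end{equation}

We next compute the integral of this Jacobian. For a smooth singular simplex $\tau:\Delta^n\rightarrow\mathcal U$, set
$$
\beta(\tau):=\int_{Y_\Lambda}\Big(\int_{\Delta^n}(\bary\circ\,\phi_\omega\circ\tau)^*\vol_X\Big)\,dm(\omega).
$$
By Lemma \ref{lem jacobian}, the inner integral is bounded by a constant depending on $\tau$ but not on $\omega$. By \eqref{eq equivariance}, it is a $\Lambda$-invariant function of $\omega$, and $\beta$ is $\Gamma$-invariant. By Stokes' theorem, $\beta$ is a cocycle. Since $\mathcal U$ is convex, its smooth singular complex is a resolution of $\R$. Hence $\beta$ defines a class in $H^n(\Gamma;\R)$, which can be computed using any equivariant augmentation preserving chain map from a free resolution to this complex.

We evaluate this class on $[M]$ in two ways. First we lift a smooth triangulation of $M$ to $X$ and apply the map $x\mapsto\nu_x$. Then we use the chain map sending $(\gamma_0,\dots,\gamma_k)$ to the simplex $a\mapsto\sum a_i^2\nu_{\gamma_io}$. If $\mathcal D\subset X$ is a fundamental domain made of simplices, we obtain from \eqref{eq pairing}
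\begin{equation}\label{eq two ways}
\int_{Y_\Lambda}\int_{\mathcal D}\Jac F_\omega(x)\,dx\,dm(\omega)=\langle c,[M]_\Omega\rangle,
\end{equation}
where
$$
c(\omega;\gamma_0,\dots,\gamma_n)=V(\phi_\omega(\nu_{\gamma_0o}),\dots,\phi_\omega(\nu_{\gamma_no})).
$$
The same argument, with $\phi_\omega$ replaced by the identity, shows that the bounded cocycle $c_0(\lambda_0,\dots,\lambda_n)=V(\nu_{\lambda_0o},\dots,\nu_{\lambda_no})$ takes the value $\vol(M)$ on the fundamental class of $N=\Lambda\backslash X=M$.

The two maps $\Omega\times\Gamma\rightarrow\mathcal M$ given by
$$
(\omega,\gamma)\longmapsto\phi_\omega(\nu_{\gamma o})\qquad\text{and}\qquad(\omega,\gamma)\longmapsto\nu_{f_\omega(\gamma)o}
$$
are both $\Gamma$-invariant and $\Lambda$-equivariant. Evaluating the bounded cocycle $V$ on the prism between them shows that $c-f^*c_0$ is the coboundary of a bounded invariant cochain. By Proposition \ref{prop degree},
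$$
|\langle c,[M]_\Omega\rangle|=|\langle c_0,f_*[M]_\Omega\rangle|=|\deg\Omega|\,m(Y_\Gamma)\vol(M)=m(Y_\Lambda)\vol(M),
$$
where the last step uses $\|M\|=\|N\|$.

Comparing with \eqref{eq jacobian one} and \eqref{eq two ways}, we see that $|\Jac F_\omega(x)|=1$ almost everywhere on $Y_\Lambda\times\mathcal D$. By equivariance and by continuity in $x$, for almost every $\omega\in\Omega$ this holds for all $x\in X$. By Lemma \ref{lem jacobian}, $F_\omega$ is a local isometry. As $X$ is complete and simply connected, $F_\omega$ is an isometry.
\end{proof}

\section{Proofs of Theorems \ref{thm rigidity} and \ref{thm taut}}\label{sec rigidity}

The remaining steps go back to Furman \cite{Furman}. They rely on the following well-known fact.

\begin{lem}\label{lem icc}
Let $\Gamma<G$ be a lattice. The only probability measure on $G$ which is invariant under conjugation by $\Gamma$ is the Dirac mass at the identity.
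\end{lem}

\begin{proof}
Let $\gamma\in\Gamma$ be loxodromic. By Poincar\'e recurrence, for almost every $g$ the sequence $\gamma^{-k}g\gamma^k$ is bounded along a subsequence $k\rightarrow+\infty$. Then $d(g\gamma^ko,\gamma^ko)$ is bounded along this subsequence, so $g$ fixes the attracting point of $\gamma$. These points form a countable dense subset of $\partial X$. Hence almost every $g$ is the identity.
\end{proof}

Let us say that a lattice $\Gamma<G$ is \emph{taut in $G$} if it satisfies the conclusion of Theorem \ref{thm taut}. Given Lemma \ref{lem icc}, the following two general statements hold.
\begin{itemize}
\item[(a)] One lattice of $G$ is taut in $G$ if and only if all of them are, and this is equivalent to the tautness of $G$ \cite[Section 2]{BFS}.
\item[(b)] Suppose that $\Gamma$ is taut in $G$ and that $\Omega$ is a coupling of $\Gamma$ with a countable group $\Lambda$. Then there are a homomorphism $\rho:\Lambda\rightarrow G$ and a measurable map $\Phi:\Omega\rightarrow G$ with $\Phi(\gamma\lambda\omega)=\rho(\lambda)\Phi(\omega)\gamma^{-1}$ almost everywhere \cite[Theorem 3.5]{Kida}, \cite[Section 2]{BFS}.
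\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm taut}]
The group $G^\circ$ contains a torsion-free cocompact lattice \cite{Borel}, and by (a) we may assume that $\Gamma$ is such a lattice. By Proposition \ref{prop isometry}, the map $\Phi(\omega)=F_\omega$ takes values in $G$ and has the required equivariance. Let $\Phi'$ be another such map. Then $\omega\mapsto\Phi(\omega)^{-1}\Phi'(\omega)$ descends to $\Lambda\backslash\Omega$, and it sends the measure of this space to a finite measure invariant under conjugation by $\Gamma$. By Lemma \ref{lem icc}, $\Phi=\Phi'$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm rigidity}]
Theorem \ref{thm taut} and (b) provide $\rho$ and $\Phi$. It remains to show that $\rho$ has finite kernel and that its image is a lattice.

If the right $\Gamma$-translates of a Borel set $U\subset G$ are disjoint, then so are the $\Gamma$-translates of $\Phi^{-1}(U)$, and thus $m(\Phi^{-1}(U))\leq m(Y_\Gamma)$. Since $\Gamma$ is discrete, preimages of compact sets have finite measure. Choose a compact set $Q\subset G$ such that $Y=Y_\Lambda\cap\Phi^{-1}(Q)$ has positive measure. For any compact $Q'\subset G$, the sets $\lambda Y$ with $\rho(\lambda)\in Q'$ are disjoint and contained in $\Phi^{-1}(Q'Q)$. So there are finitely many of them. This shows that $\ker\rho$ is finite and that $\rho(\Lambda)$ is discrete.

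Finally, $\Phi$ induces a map $\Lambda\backslash\Omega\rightarrow\rho(\Lambda)\backslash G$. The image of the measure of $\Lambda\backslash\Omega$ is a nonzero finite measure, invariant under right translation by $\Gamma$. Averaging its right translates over $\Gamma\backslash G$ gives a nonzero finite $G$-invariant measure on $\rho(\Lambda)\backslash G$. Hence $\rho(\Lambda)$ is a lattice.
\end{proof}

\end{document}
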